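\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\mathbf e}
\newcommand{\vin}{\varrho^{\rm in}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\spp}{\mathsf p}
\newcommand{\sq}{\mathsf q}
\newcommand{\so}{\mathsf o}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

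\begin{document}
\title[Self-similar blow-up of 3-D inhomogeneous NS equations]
{Discretely self-similar blow-up of 3-D inhomogeneous incompressible Navier-Stokes equations without swirl and without vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonzero backward discretely self-similar strong solution of the unforced inhomogeneous incompressible Navier-Stokes equations in $\R^3$. Its density is bounded from above and from below, and the flow is axisymmetric without swirl. In the same class we construct a solution with initial velocity in $H^1$ which blows up in finite time, exactly at Leray's rate, while its norm in $\dot B^{1/2}_{2,\infty}$ stays bounded. Thus the global regularity theorem of Ladyzhenskaya and Ukhovskii-Yudovich fails for bounded densities without vacuum, and it fails through a Type I singularity. In particular, smallness cannot be replaced by boundedness in the refined Fujita-Kato theorem of Abidi, Gui and Zhang, even for these flows.
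\end{abstract}
\maketitle

\section{Introduction}

This paper is about singularities of the 3-D inhomogeneous incompressible Navier-Stokes equations
\begin{equation}\label{INS}
\begin{cases}
\pa_t\rho+\dive(\rho u)=0\qquad(x\in\R^3),\\
\rho(\pa_tu+u\cdot\na u)-\Delta u+\na\Pi=0,\\
\dive u=0,
\end{cases}
\end{equation}
for the density $\rho$, the velocity $u$ and the pressure $\Pi$ of a fluid (see \cite{Li}). There is no force and no boundary. There is no vacuum either, since we always require that
\begin{equation}\label{bdd}
0<c_0\le\rho\le C_0<\infty .
\end{equation}
Both \eqref{INS} and \eqref{bdd} are preserved by the scaling
\begin{equation}\label{scal}
(\rho,u)(t,x)\longmapsto\bigl(\rho(\la^2t,\la x),\,\la u(\la^2t,\la x)\bigr).
\end{equation}

For $\rho=1$, Fujita and Kato \cite{FK} obtained global solutions from small data in the critical space $\dot H^{1/2}$. Under the sole condition \eqref{bdd}, Paicu, Zhang and Zhang \cite{PZZ} solved \eqref{INS} for data in $H^1$. The critical regularity was reached by Zhang \cite{Zh} and Danchin and Wang \cite{DW} in $\dot B^{1/2}_{2,1}$, and by Hao, Shao, Wei and Zhang \cite{HSWZ} in $\dot H^{1/2}$. Our starting point is the following refinement, due to Abidi, Gui and Zhang.

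\begin{thm}[\cite{AGZ}]\label{thm0}
Suppose that $\rho_0$ obeys \eqref{bdd} and that $u_0\in\dot H^{1/2}(\R^3)$ is solenoidal. If $\|u_0\|_{\dot B^{1/2}_{2,\infty}}$ is smaller than a constant determined by $c_0$ and $C_0$, then these data generate a unique global solution of \eqref{INS}, with $u\in C([0,\infty);\dot H^{1/2})\cap L^4(\R^+;\dot H^1)$.
\end{thm}

The assumption $u_0\in\dot H^{1/2}$ was removed in \cite{HSWZZ}, which yields small forward self-similar solutions.

The main question left by this theory is what happens without smallness. The most favorable setting is that of axisymmetric flows without swirl,
$$\rho=\rho(t,r,x_3),\qquad u=u^r(t,r,x_3)e_r+u^3(t,r,x_3)e_3,\qquad r=(x_1^2+x_2^2)^{1/2}.$$
For constant density, Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY} proved that such flows are globally regular, whatever their size. For variable density, Abidi and Zhang \cite{AZ} proved this when $(\rho_0^{-1}-1)/r$ is small in $L^\infty$ in terms of the velocity. Guo, Wang and Xie \cite{GWX} treated the exterior of a cylinder.

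The classical scenario for a singularity is the backward self-similar one of Leray \cite{Le}. For constant density it was excluded in \cite{NRS,Ts}. Its discrete version was excluded for scaling factors near $1$ in \cite{CW}, and Type I singularities of axisymmetric flows were excluded in \cite{CSTY,KNSS}. In the opposite direction, blow-up for constant density under a smooth force was proved by OpenAI in 2026; see the simplified proof of Lei and Ren \cite{LR}. As reported there, Alp\"oge and Buckmaster have announced an unforced discretely self-similar blow-up. By \cite{La,UY}, no example with constant density can be axisymmetric without swirl. For the inhomogeneous Euler equations, Chen, Deng, Luo and Yin \cite{CDLY} recently found smooth swirl-free flows whose vorticity blows up while the velocity stays bounded.

We call $(\rho,u,\na\Pi)$ a \emph{strong solution} on a time interval if it solves \eqref{INS}, satisfies \eqref{bdd} for some $c_0,C_0$, and on each compact subinterval
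$$u\in L^\infty_t(\dot H^1(\R^3)),\qquad \pa_tu,\ \na^2u,\ \na\Pi\in L^2_t(L^2(\R^3)).$$
We prove the following two theorems.

\begin{thm}[Self-similar singularity]\label{thm1}
There exist $\la>1$ and a strong solution of \eqref{INS} on $(-\infty,0)$ which is axisymmetric without swirl, is invariant under \eqref{scal}, and satisfies for all $t<0$
\begin{equation}\label{rate}
C^{-1}|t|^{-\frac14}\le\|\na u(t)\|_{L^2}\le C|t|^{-\frac14},\qquad \|u(t)\|_{\dot B^{1/2}_{2,\infty}}\le C .
\end{equation}
\end{thm}

\begin{thm}[Type I blow-up with finite energy]\label{thm2}
There exists a strong solution of \eqref{INS} on $[0,1)$, axisymmetric without swirl, such that $u\in C([0,1);H^1(\R^3))$ and
$$C^{-1}(1-t)^{-\frac14}\le\|\na u(t)\|_{L^2}\le C(1-t)^{-\frac14},\qquad \|u(t)\|_{\dot B^{1/2}_{2,\infty}}\le C .$$
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] By the weak-strong uniqueness theorem of \cite{HSWZ}, the solution of Theorem \ref{thm2} is the one given by the local theory \cite{PZZ}. So an a priori bound on the norm used in Theorem \ref{thm0} does not prevent blow-up. Neither does a bound in $L^{3,\infty}\supset\dot B^{1/2}_{2,\infty}$.
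\item[(2)] The singularity is caused by the density. With any constant density, the same initial velocity gives a global smooth flow.
\item[(3)] As in Theorem \ref{thm0}, the density is only bounded: it oscillates at all scales near the origin. The ratio $C_0/c_0$ is large. We do not settle the case of smooth or nearly constant densities.
\end{itemize}
\end{rmk}

\noindent{\bf Scheme of the proof and organization of the paper.}

We use a large density which oscillates at the scale $\ep|x|$. To leading order, the mean velocity is then a function of the time integral of the pressure force, and the system becomes a problem of electrical conduction. Light fluid conducts and heavy fluid insulates. A fine laminate blocks slow signals, because viscosity locks its layers together, but it conducts fast ones.

In a laminate the pressure also creates an unstable shear flow. A slightly corrugated laminate therefore answers the voltage $e^t$ with an additional current $ce^{\La t}$. The key point is that $\La$ is as large as we please, while $c$ is small but independent of $\La$. We charge about $1/c$ such laminates in parallel and discharge them in series, as in the Marx generator of electrical engineering. The resulting device turns the voltage $e^t$ into the voltage $e^{\La t}$. This is exactly the input needed by a copy of the device reduced by the factor $\la=\sqrt\La$.

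The idea of a fluid machine which abruptly passes its energy to a smaller copy of itself is due to Tao \cite{Tao}. Amplification of each scale by the preceding one also underlies \cite{CMZ,CDLY}. Our linear conduction law is an analogue of Darcy's law with memory \cite{Al}. The instability is that of Meshalkin and Sinai \cite{MS}, and we follow it by the method of Grenier \cite{Gr}.

Section \ref{S2} introduces the cell problem and some linear estimates. Section \ref{S3} studies the unstable cell. Section \ref{S4} builds the device and solves the homogenized problem. Section \ref{S5} corrects the homogenized solution into an exact one. Appendix \ref{SA} contains two facts on linear instability.

\medbreak\noindent{\bf Notations:} We fix
$$m=57,\qquad N=5000,\qquad n=20N,$$
and always write $\La=\la^2$. The other parameters are chosen in this order: $\delta,\eta$ (Section \ref{S3}); $M$; $\La$; $\nu$; $\gamma,\gamma'$ (Section \ref{S4}); and $\ep$ (Section \ref{S5}). Each section says what the constants in $\lesssim$ may depend on. Time is nonpositive, and $\dot f=\pa_tf$. A scalar or vector field on $\R^3$ is \emph{symmetric} if it is invariant under all orthogonal maps fixing $e_3$. For vector fields this means axisymmetric without swirl.

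\section{Preliminaries}\label{S2}

Let $\ep,\nu\in(0,1]$. If $(\rho,v,p)$ solves
\begin{equation}\label{INSe}
\pa_t\rho+\ep v\cdot\na\rho=0,\qquad\rho(\pa_tv+\ep v\cdot\na v)-\nu\ep^2\Delta v+\na p=0,\qquad\dive v=0,
\end{equation}
then $(\rho/(\nu\ep^2),\ep v,p/(\nu\ep))$ solves \eqref{INS}. We shall solve \eqref{INSe} for one pair $(\ep,\nu)$.

We first define a space of signals. Set
$$\psi(t)=e^t+\La^{-2}(1-t)^{-N},\qquad\phi(t)=e^t+\La^{-2}(1-t)^{\frac12-N}.$$
For a Hilbert space $H$, let $\cS(H)$ consist of the $f:(-\infty,0]\to H$ with $f(-\infty)=0$ and
$$\|f\|_{\cS}=\sup_{t\le0}\ \psi(t)^{-1}\|\dot f\|_{L^2(-\infty,t;H)}<\infty .$$
We write $\cS$ when $H=\R$ or $\R^2$.

\begin{lem}\label{signal}
The following hold with constants independent of $\La$.
\begin{itemize}
\item[(1)] $\int_{-\infty}^t\|\dot f\|\lesssim\phi(t)\|f\|_\cS$.
\item[(2)] If $G(z):H\to H'$ is bounded and holomorphic in $\re z>0$, then $G(\pa_t)$ maps $\cS(H)$ to $\cS(H')$ with norm at most $\sup\|G(z)\|$.
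\item[(3)] $\|f(\mu\,\cdot)\|_\cS\le\mu^{1/2}\|f\|_\cS$ for $\mu\ge1$, and $\|f(\mu\,\cdot)\|_\cS\lesssim\La^2\mu^{-N}\|f\|_\cS$ for $\mu\le1$.
\end{itemize}
\end{lem}
\begin{proof}
For (1), apply the Cauchy-Schwarz inequality on consecutive intervals of lengths $1,2,4,\dots$ to the left of $t$. By the Paley-Wiener theorem, $G(\pa_t)$ is causal and has the stated norm on $L^2(\R)$. It thus has at most that norm on each $L^2(-\infty,t)$, which gives (2). Part (3) is a change of variables.
\end{proof}

Let $\mathbb T=(\R/\frac{8\pi}3\Z)\times(\R/2\pi\Z)$, let $\langle\cdot\rangle$ be the mean value on $\mathbb T$, and put $\e=(1,0)$. The \emph{cell problem} with forcing $E\in\cS$ is
\begin{equation}\label{cell}
\begin{cases}
\pa_t\varrho+V\cdot\na\varrho=0,\qquad\dive V=0\qquad(y\in\mathbb T),\\
\varrho(\pa_tV+V\cdot\na V)-\nu\Delta V+\na Q=\dot E(t),\\
(\varrho,V)|_{t=-\infty}=(\vin,0).
\end{cases}
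\end{equation}
Here $\vin$ is smooth and positive. We call it a \emph{laminate} if it depends only on $y_2$.

\begin{lem}\label{lam}
For a laminate one has $\langle V\rangle=K(\pa_t)E$, where
$$K(z)={\rm diag}\bigl(\kappa(z),\langle\vin\rangle^{-1}\bigr),\qquad\kappa(z)=\bigl\langle(\vin-\nu z^{-1}\pa_2^2)^{-1}1\bigr\rangle .$$
The conductivity $\kappa$ is holomorphic in $\re z>0$ and continuous up to the boundary and to $z=\infty$. It lies in the same closed quadrant as $z$, and
$$\re\kappa\ge\langle\vin\rangle^{-1},\qquad|\kappa-\langle\vin\rangle^{-1}|\le\kappa(\infty)-\langle\vin\rangle^{-1},\qquad\kappa(\infty)=\langle1/\vin\rangle.$$
Moreover there are two laminates whose conductivities $s_1,s_2$ satisfy, with absolute constants,
\begin{equation}\label{switch}
|s_i(z)|\lesssim\la^{-\frac12}\ \text{ if }|z|\le\la^{i-1},\qquad|s_i(z)|\gtrsim\la^{\frac12}\ \text{ if }|z|\ge\la^{i}.
\end{equation}
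\end{lem}
\begin{proof}
The solution is independent of $y_1$ and $V_2=E_2/\langle\vin\rangle$. In the frame moving with $V_2$ we have $\vin\pa_tV_1-\nu\pa_2^2V_1=\dot E_1$, which gives the formula. Expand in the solutions of $-\nu\varphi_j''=\mu_j\vin\varphi_j$, orthonormal for the weight $\vin$. This gives
$$\kappa(z)=\sum_{j\ge0}\langle\varphi_j\rangle^2\frac z{z+\mu_j},\qquad\mu_0=0,\quad\langle\varphi_0\rangle^2=\langle\vin\rangle^{-1},\quad\sum_j\langle\varphi_j\rangle^2=\langle1/\vin\rangle .$$
The general properties follow, together with $|\kappa(z)|\approx\kappa(|z|)$.

Now take $\vin=\varrho^\flat(py_2)$, where $\varrho^\flat=\la^{1/2}$ on $[0,1]$, $\varrho^\flat=\la^{-1/2}$ on $[2,3]$, and $p$ is an integer with $\nu p^2\approx\la^{i-1/2}$. For $\tau>0$,
$$\kappa(\tau)=\sup_\varphi\ \langle\varphi\rangle^2\big/\bigl\langle\varrho^\flat\varphi^2+\nu p^2\tau^{-1}|\varphi'|^2\bigr\rangle .$$
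Poincar\'e's inequality gives $\kappa(\tau)\lesssim\la^{-1/2}+\tau/(\nu p^2)$. A test function supported in $[2,3]$ gives $1/\kappa(\tau)\lesssim\la^{-1/2}+\nu p^2/\tau$. This proves \eqref{switch}.
\end{proof}

We shall use two scaling rules, for $p$ a perfect square. The laminate $p\vin(\sqrt p\,y_2)$ has conductivity $\kappa/p$. Also,
\begin{equation}\label{cellscal}
\bigl(p\varrho(t,py),\,p^{-1}V(t,py)\bigr)\ \text{ solves \eqref{cell} if $(\varrho,V)$ solves it with viscosity $\nu p$.}
\end{equation}

We say that $F$ \emph{decays at rate $N'$} in $H$ if $\|F\|_{L^2(-\infty,t;H)}\lesssim(1-t)^{-N'}$.

\begin{lem}\label{gron}
Let $N_1\ge N_2\ge2$, and let $\mathsf g$ decay at rate $N_2$. Let $w,\sigma$ be defined on $[t_*,0)$ with $w(t_*)=0$, and let $\mathsf e(t)\ge\|\dot w\|_{L^2(t_*,t)}$ be locally bounded. Suppose that
$$\|\sigma(t)\|\lesssim\sigma_0+\int_{t_*}^t\|w\|,\qquad
\mathsf e(t)^2\lesssim F_0^2(1-t)^{-2N_1}+\int_{t_*}^t\mathsf g^2\bigl(\mathsf e^2+\|w\|^2+\|\sigma\|^2\bigr).$$
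Then $(1-t)^{N_1}\mathsf e(t)\lesssim F_0+(1-t_*)^{N_1-N_2}\sigma_0$, uniformly in $t_*$.
\end{lem}
\begin{proof}
Let $\mathsf m(t)=\sup_{t'\le t}(1-t')^{N_1}\mathsf e(t')$. As in Lemma \ref{signal}(1), $\|w\|+\|\sigma\|\lesssim\sigma_0+(1-t)^{3/2-N_1}\mathsf m$. Hence
$$\mathsf m(t)^2\lesssim F_0^2+(1-t_*)^{2(N_1-N_2)}\sigma_0^2+\int_{t_*}^t\mathsf g^2(1-t')^3\mathsf m^2\,dt'.$$
Since $\mathsf g^2(1-t)^3$ is integrable, Gronwall's lemma applies.
\end{proof}

A solution of \eqref{cell} is \emph{regular} if, in every $H^s(\mathbb T)$, $\varrho$ is bounded and $\pa_tV$ decays at rate $N$. Any solution with $\|V\|_{H^3}\lesssim\phi$ is regular. To see this, apply $\pa^\alpha$ to the momentum equation, test with $\pa^\alpha\pa_tV$, and use induction on $|\alpha|$; the commutator $[\pa^\alpha,\varrho]\pa_tV$ is controlled by the previous step. The same argument handles the linearized problem
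\begin{equation}\label{lincell}
\begin{cases}
\pa_t\sigma+V\cdot\na\sigma+U\cdot\na\varrho=\mathsf r,\qquad\dive U=0,\\
\varrho(\pa_tU+V\cdot\na U+U\cdot\na V)+\sigma(\pa_tV+V\cdot\na V)-\nu\Delta U+\na q=\mathsf R,\\
(\sigma,U)|_{t=-\infty}=(\sigma^{\rm in},0).
\end{cases}
\end{equation}

\begin{lem}\label{lin}
Let $(\varrho,V)$ be regular. Suppose that, for every $s$, $\sigma^{\rm in}\in H^s$, $\mathsf r\in L^1(H^s)$, and $\mathsf R$ decays at rate $N-1$ in $H^s$. Then \eqref{lincell} has a unique solution such that, in every $H^s$, $\sigma$ is bounded and $\pa_tU,\na^2U,\na q$ decay at rate $N-1$.

The same holds if we impose $\langle U\rangle=0$ and add to $\mathsf R$ an unknown vector $f(t)$. This vector also decays at rate $N-1$.
\end{lem}
\begin{proof}
Start at a finite time $t_*$, and let $\mathsf e(t)^2=\int_{t_*}^t\|\pa_tU\|_{H^s}^2+\sup_{[t_*,t]}\|\na U\|_{H^s}^2$. The transport estimate for $\sigma$, and testing with $\pa^\alpha\pa_tU$, give the hypotheses of Lemma \ref{gron} by induction on $s$. Here $N_1=N_2=N-1$ and $\mathsf g=\|V\|_{H^{s+3}}+\|\pa_tV\|_{H^{s+3}}$. The Stokes estimate then bounds $\na^2U$ and $\na q$, and we let $t_*\to-\infty$. If $\langle U\rangle=0$, the vector $f$ disappears from the tested equations. It is recovered by taking the mean of the momentum equation.
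\end{proof}

\section{The unstable cell}\label{S3}

In this section constants are independent of $\La$ and $\nu$, and $o(1)$ refers to $\La\to\infty$. Put $\ell=(\log\La)^2$. We use the space $\cS_0=\{f\in\cS:f(0)=0\}$, and the space $\mathcal B$, which is $\cS$ with the norm
$$\|b\|_{\mathcal B}=\inf\bigl\{\ell\|b'\|_\cS+\|b''\|_\cS:\ b(t)=b'(t)+b''(\La t)\bigr\}.$$

\begin{prop}\label{P3}
There are $\delta,\eta\in(0,\frac14)$ and $\mathbf n\in\R^2$ with $\mathbf n_1<0$ such that the following holds for large $\La$, for some $A\approx\La$, and for $0<\nu\le\nu(\La)$. Let
$$E=e^t\e+f+b,\qquad\|f\|_{\cS_0},\ \|b\|_{\mathcal B},\ |a|\le\eta .$$
There is $\beta^{\rm in}\in C^\infty(\mathbb T)$, analytic in $(f,b)$, with $|\beta^{\rm in}|\le1$, such that \eqref{cell} with forcing $AE$ and
$$\vin=1-\delta(\sin y_2+a\beta^{\rm in})$$
has a regular solution with
\begin{equation}\label{flux}
\langle V\rangle(t)=A\bigl(K(\pa_t)E(t)+a^2\cN(f,b,a)(\La t)\bigr).
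\end{equation}
Here $K$ belongs to the laminate $1-\delta\sin y_2$. The map $\cN$, with values in $\cS$, is bounded in $C^{m+3}$ uniformly in $\La$ and $\nu$. Moreover $\cN(f,0,0)-e^t\mathbf n=o(1)$ in the $C^1$ norm with respect to $f$.
\end{prop}

Write $\varrho=1-\delta\beta$, $V=A(E+\delta W)$ and $\Gamma=\delta A$, and pass to the frame moving with velocity $AE$. Then \eqref{cell} becomes
\begin{equation}\label{bW}
\begin{cases}
\pa_t\beta+\Gamma W\cdot\na\beta=0,\qquad\dive W=0,\\
(1-\delta\beta)(\pa_tW+\Gamma W\cdot\na W)-\nu\Delta W+\na q=\beta\dot E .
\end{cases}
\end{equation}
This also makes sense for $\delta=0$ and for $\nu=0$. For $\nu=0$ it has the laminar solution
$$(\sin y_2,\ E_1\mathsf U\e),\qquad\mathsf U=\frac{\sin y_2}{1-\delta\sin y_2}.$$
We use the time variable $\theta(t)=\Gamma\int_{-\infty}^t\phi$, and set $\Theta=\theta(0)$. We write $\|\cdot\|_s$ for the norm of $H^s(\mathbb T)$.

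\begin{lem}\label{en}
Let $3\le s\le m+12$ and $0\le\nu\le1$. Let $(\beta,W)$ solve \eqref{bW}, and let $(\tilde\beta,\tilde W)$ solve it up to errors $(\mathsf r,\mathsf R)$. Assume that
$$\|\beta\|_s+\|\tilde\beta\|_{s+1}\le C_1,\qquad\|W\|_s+\|\tilde W\|_{s+1}\le C_1\phi,$$
and that $|\dot E|+\|\pa_t\tilde W\|_s\le C_1\Gamma\phi^2+\mathsf g$ with $\int_{-\infty}^t\mathsf g\le C_1\phi(t)$. If $\delta$ is small in terms of $C_1$, then $\mathsf x(t)=\sup_{(-\infty,t]}\bigl(\|\beta-\tilde\beta\|_s+\|W-\tilde W\|_s/\phi\bigr)$ satisfies
$$\mathsf x(t)\le C_*\Bigl(\|(\beta-\tilde\beta)(-\infty)\|_s+\int_{-\infty}^t\|\mathsf r\|_s+\sup_{t'\le t}\frac1{\phi(t')}\int_{-\infty}^{t'}\|\mathsf R\|_s+\int_0^{\theta(t)}\mathsf x\,d\theta\Bigr),$$
where $C_*$ depends only on $C_1$.
\end{lem}
\begin{proof}
Let $\sigma=\beta-\tilde\beta$, $Z=W-\tilde W$ and $D=\pa_t+\Gamma W\cdot\na$. Then $\varrho DZ-\nu\Delta Z+\na q=F$, where
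$$\|F\|_s\lesssim\mathsf f:=\Gamma\phi\|Z\|_s+(\Gamma\phi^2+\mathsf g)\|\sigma\|_s+\|\mathsf R\|_s .$$
The pressure equation gives $\|DZ\|_{s-1}\lesssim\mathsf f+\nu\|\na Z\|_s$. Apply $\pa^\alpha$, $|\alpha|\le s$, and test with $\pa^\alpha Z$. The commutator $[\pa^\alpha,\varrho]DZ$ occurs only for $\alpha\ne0$. Its viscous part contributes at most $C\delta\nu\|\na Z\|_s^2$, which the dissipation absorbs. Therefore
\begin{equation}\label{two}
\begin{split}
&\|Z(t)\|_s\lesssim\int_{-\infty}^t\mathsf f,\\
&\|\sigma(t)\|_s\lesssim\|\sigma(-\infty)\|_s+\int_{-\infty}^t\bigl(\Gamma\phi\|\sigma\|_s+\Gamma\|Z\|_s+\|\mathsf r\|_s\bigr).
\end{split}
\end{equation}
Divide the first inequality by the increasing function $\phi$. The term with $\mathsf g$ is then at most $C\sup\|\sigma\|_s$, which the second inequality controls.
\end{proof}

Let $\nu=0$, and write $(\beta,W)=(\sin y_2+\beta',E_1\mathsf U\e+\phi w)$ and $X=(\beta',w)$. The linearized system is
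\begin{equation}\label{ode}
\begin{split}
&\pa_\theta X=(L+B(\theta))X,\\
&LX=-\bigl(\mathsf U\pa_1\beta'+w_2\cos y_2,\ \mathbb P_\delta(\mathsf U\pa_1w+\mathsf U'w_2\e)\bigr).
\end{split}
\end{equation}
Here $\mathbb P_\delta$ is the projection onto solenoidal fields which is orthogonal for the weight $1-\delta\sin y_2$. Each frequency $\mu\in\frac34\Z$ in $y_1$ is preserved. At a fixed frequency, $L$ and $B$ are bounded on every $H^s$, they depend continuously on $\delta$, and
\begin{equation}\label{B}
\|B\|\lesssim|E_1/\phi-1|+(|\dot E|+\dot\phi)/(\Gamma\phi^2).
\end{equation}
For $\delta=0$ the operator $L$ is triangular. By Lemma \ref{A1}, its spectrum is imaginary, except for two simple eigenvalues $\pm\omega_0$ at each of the frequencies $\pm\frac34$.

The fluid starts at rest, so the instability has to be triggered by the density alone. The next lemma shows that this is possible.

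\begin{lem}\label{seed}
Let $\delta=0$ and $E=e^t\e$, and replace $\phi$ by $e^t$. There is a smooth $\beta^\sharp$ of frequency $\frac34$ such that the linearized solution with $(\beta',\phi w)|_{t=-\infty}=(\beta^\sharp,0)$ converges in direction to the unstable eigenvector as $\theta\to\infty$.
\end{lem}
\begin{proof}
After a shift of time, $\Gamma=1$ and $\theta=e^t$, and we let $t$ range over $\R$. Put $\bar W=e^t\sin y_2\,\e$, $W'=e^tw$ and $D=\pa_t+\bar W\cdot\na$. We represent the perturbation by a solenoidal displacement $\xi$ of frequency $\frac34$:
$$W'=D\xi-\xi\cdot\na\bar W,\qquad\beta'=-\xi_2\cos y_2 .$$
A direct computation turns the linearized system into $D^2\xi+\na q=0$. Hence, for two solutions and with the $L^2$ inner product,
\begin{equation}\label{vir}
\frac d{dt}\re(\xi,D\xi)=\|D\xi\|^2,\qquad\frac d{dt}\bigl[(D\xi,\tilde\xi)-(\xi,D\tilde\xi)\bigr]=0 .
\end{equation}
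The field $\xi$ is determined by $\xi_2$, and $D\xi_2=W'_2$. So $(\xi_2,w)$ solves a system like \eqref{ode}, with the same spectral picture and with $B=O(1/\theta)$. Lemma \ref{A2}(3) gives a nonzero solution $\tilde\xi$ with $(\tilde\xi_2,\tilde w)=O(e^{-3\omega_0\theta/4})$.

As $t\to-\infty$ we have $\tilde\xi=O(|t|)$ and $D\tilde\xi=\pi+O(|t|e^t)$ for some solenoidal $\pi$. By \eqref{vir}, $\re(\tilde\xi,D\tilde\xi)(t)=-\int_t^\infty\|D\tilde\xi\|^2$, which does not tend to zero as $t\to-\infty$. Thus $\pi\ne0$.

Choose a smooth solenoidal $\xi^{\rm in}$ with $(\xi^{\rm in},\pi)\neq0$. Let $\xi$ be the solution with $(\xi,W')|_{t=-\infty}=(\xi^{\rm in},0)$. The conserved quantity in \eqref{vir} equals $-(\xi^{\rm in},\pi)\ne0$. So $w$ cannot be $O(e^{\omega_0\theta/2})$, and Lemma \ref{A2}(3) gives the claim with $\beta^\sharp=-\xi_2^{\rm in}\cos y_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
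Fix $C_1$ in Lemma \ref{en} so as to cover the laminar solution and its perturbations of size at most one. Then fix an integer $d$ with $\frac34\omega_0(d+1)>C_*+1$. In the first three steps $\nu=0$.

\smallskip\noindent{\bf Step 1. The linear solution.}
We work with the frequencies $|\mu|\le\frac34d$, in the spaces $H^s$ with $s\le m+15+2d$. For small $\delta$, the spectrum of $L$ lies in $\re z<\omega_0/4$, except for a simple eigenvalue $\varsigma$ near $\omega_0$ at frequency $\frac34$, and its conjugate at frequency $-\frac34$. Let $X_*$ be the eigenvector, and set
$$\omega=\re\varsigma,\qquad\Gamma=\La/(2\omega),\qquad A=\Gamma/\delta.$$

In this step we allow complex $f,b$ of norm at most $2\eta$. For $\theta\ge1$ we have $\phi=e^t(1+O(\La^{-1}))$ and $\Gamma\phi\approx\theta$. Also $|f(t)|\lesssim|t|^{1/2}$, because $f(0)=0$. So \eqref{B} and Lemma \ref{signal}(1) give
\begin{equation}\label{B2}
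\int_\theta^{\theta+1}\|B\|\lesssim\eta+\theta^{-\frac12}\quad(1\le\theta\le\Theta-1),\qquad\int_{\Theta-\ell}^\Theta\|B\|\lesssim\|b\|_{\mathcal B}+o(1).
\end{equation}
Choose $\theta_0$ large, and then $\delta$ and $\eta$ small. The inequalities \eqref{two} also hold for the linearized system. They show that at $\theta=\theta_0$ the solution issued from $(\beta^\sharp,0)$ differs from that of Lemma \ref{seed} by $O(\delta+\eta+\La^{-1})$. Hence Lemma \ref{A2}(2) applies on $[\theta_0,\Theta]$.

Divide this solution by its component along $X_*$ at $\theta=\Theta$. Do the same at frequency $-\frac34$, and call the sum $X^{(1)}$. Its initial density is our $\beta^{\rm in}$. It is analytic in $(f,b)$, and it is real for real $(f,b)$. By \eqref{B2} and Lemma \ref{A2}(2),
$$\|X^{(1)}(\theta)\|\lesssim g(\theta):=\exp\Bigl(-\omega(\Theta-\theta)+\frac\omega8(\Theta-\ell-\theta)_+\Bigr).$$
In particular $\|\beta^{\rm in}\|\lesssim g(0)\le e^{-c\La}$.

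\smallskip\noindent{\bf Step 2. The nonlinear solution.}
Insert $\sum_{j=1}^da^jX^{(j)}$ in \eqref{bW}. For $j\ge2$, $X^{(j)}$ solves \eqref{ode} with zero data and with a source which is multilinear in the earlier terms and their first derivatives. The coefficients of the source are $1$, $E_1/\phi$ and $\dot E/(\Gamma\phi^2)$. The function $g^j$ grows at a rate at least $\frac74\omega$, while the propagator grows at a rate at most $\frac32\omega$, by Lemma \ref{A2}(1). Using \eqref{two} for $\theta\le\theta_0$ and Duhamel's formula afterwards, we get $\|X^{(j)}\|\lesssim g^j$. Cauchy's inequalities give the same bound for the derivatives in $(f,b)$ on the ball of radius $\eta$.

From now on $f$ and $b$ are real. The errors of the truncated sum satisfy
$$\|\mathsf r\|\lesssim|a|^{d+1}g^{d+1}\Gamma\phi,\qquad\|\mathsf R\|\lesssim|a|^{d+1}g^{d+1}(\Gamma\phi^2+|\dot E|).$$
The function $g^{d+1}$ grows at a rate larger than $C_*+1$. So Lemma \ref{en}, Gronwall's lemma and a continuity argument show, for small $\eta$, that the exact solution exists up to $t=0$. It differs from the truncated sum by $O(|a|^{d+1}g^{d+1})$ in $H^{m+12}$.

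Differentiate the equations for this difference $j\le m+5$ times in $(f,b,a)$. The principal part is unchanged, and the new sources contain lower parameter derivatives with one more derivative in $y$. By induction, the same estimate bounds the $j$-th derivative by $Cg^{d+1}$ in $H^{m+12-j}$.

We define $\cN$ by $a^2\cN(\La t)=\delta\langle\phi w\rangle(t)$, which is \eqref{flux}. Terms of first order in $a$ have frequency $\pm\frac34$ and thus zero mean. So the equation for $W$ gives
$$|\pa_t\langle\phi w\rangle|\lesssim a^2g^2(\Gamma\phi^2+|\dot E|).$$
Since $\|\dot E\|_{L^2(-\infty,t)}\lesssim\La^{1/2}\psi(t)$ and $\phi^{3/2}\lesssim\psi$, it follows that
\begin{equation}\label{Nb}
\|\dot\cN\|_{L^2(-\infty,\La t)}\lesssim g^2(\theta(t))\,\psi(t).
\end{equation}
The same holds for the derivatives of $\cN$ of order at most $m+3$.

If $\Theta-\theta\le\ell$, then $g^2=e^{\La t}(1+o(1))$. If $\Theta-\theta\ge\ell/4$, then $g^2$ is smaller than any power of $1/\La$, while $\psi(t)\lesssim\La^{N+2}\psi(\La t)$. So the right side of \eqref{Nb} is $O(\psi(\La t))$ in the first range and $o(1)\psi(\La t)$ in the second. This is the $C^{m+3}$ bound.

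\smallskip\noindent{\bf Step 3. The limit.}
Let $b=0$. On $[\Theta-\ell,\Theta]$, the coefficients differ by $o(1)$ in $L^1(d\theta)$ from those of the unforced Euler system near the steady state $(\sin y_2,\mathsf U\e)$. By Lemma \ref{A2},
\begin{align*}
X^{(1)}&=X^{(1)}_\infty+o(g)\quad\text{ on }[\Theta-\ell/2,\Theta],\qquad X_\infty^{(1)}=2\re\bigl(e^{\varsigma(\theta-\Theta)}X_*\bigr),\\
X^{(2)}&=X^{(2)}_\infty+o(g^2)\quad\text{on }[\Theta-\ell/4,\Theta].
\end{align*}
Here $X^{(2)}_\infty$ is the second order term for the unforced system, given by Duhamel's integral from $\theta=-\infty$. Its mean velocity has the form $\delta^{-1}e^{2\omega(\theta-\Theta)}\mathbf n$, and this defines $\mathbf n$. In the equation for $\dot\cN$, the terms containing $\dot E$ now contribute only $O(\La^{-1/2}g^2)$ to \eqref{Nb}. Hence $\cN(f,0,0)-e^t\mathbf n=o(1)$ in $\cS$, uniformly in $f$. Interpolation with the $C^2$ bound gives the same in $C^1$.

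It remains to find the sign of $\mathbf n_1$. The unforced system conserves $\langle\varrho W\rangle$, $\langle\varrho|W|^2\rangle$ and $\langle\beta^2/\varrho\rangle$. Therefore, to each order in $a$,
$$\langle W_1\rangle={\rm const}+\delta\langle\beta W_1\rangle={\rm const}-\frac\delta2\bigl\langle\varrho\,|W-\beta\e/\varrho|^2\bigr\rangle .$$
At the steady state $W=\beta\e/\varrho$. The component $w_2$ of $X_*$ is not zero, for otherwise $w=0$ and $\varsigma$ would be imaginary. The terms of order $a^2$ thus give $\mathbf n_1<0$.

\smallskip\noindent{\bf Step 4. Small viscosity.}
We keep the same $\beta^{\rm in}$. Changing $a$ into $-a$ is a translation in $y_1$, so $\langle V\rangle$ is even in $a$ and \eqref{flux} still defines a smooth map $\cN$.

Consider first the times with $\theta\le1$. There the viscous laminar solution satisfies $\|\pa_t\tilde W\|_{L^2(-\infty,t;H^s)}\lesssim\psi(t)$ uniformly in $\nu$, as one sees by testing with $\pa^\alpha\pa_t\tilde W$. By Lemma \ref{en}, our solution differs from it by $\mathsf x\lesssim g(0)$. Testing the equation for the difference $Z$ with $\pa_tZ$ gives $\|\pa_tZ\|_{L^2(-\infty,t;L^2)}\lesssim\La g(0)\psi(t)$. The same holds for the parameter derivatives. As $g(0)\le e^{-c\La}$, these times contribute $o(1)$ to the $C^{m+3}$ norm of $\cN$, uniformly in $\nu$.

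Next fix $\La$ and compare with the inviscid solution, whose error is $-\nu\Delta\tilde W$. We use Lemma \ref{en} with $\phi$ replaced by $C_\La(1-t)^{-2}$, which does not affect its proof. It shows that the viscous solution exists up to $t=0$ for small $\nu$. It also shows that $\dot\cN$ and its parameter derivatives converge in $L^2(\R^-)$ as $\nu\to0$, uniformly in $(f,b,a)$. On the times with $\theta\ge1$ the weight $\psi(\La t)$ has a positive lower bound. So both conclusions persist for $\nu\le\nu(\La)$.
\end{proof}

\section{The homogenized solution}\label{S4}

From now on a cell vector $(V_1,V_2)$ attached to a point $x$ is identified with $V_1e_3+V_2e_r$. In particular $\e=e_3$. In this section constants in $\lesssim$ and $O(\cdot)$ may depend on an integer $M$, but not on $\La$, and $o(1)$ refers to $\La\to\infty$ with $M$ fixed. The letter $C^\circ$ denotes constants independent of both $M$ and $\La$.

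\subsection{The medium}
Put $\iota=\lfloor\log\La\rfloor^{-4}$. Consider the graph with vertices
$$\so,\qquad\spp_0,\dots,\spp_n,\qquad\sa_i,\sbb_i,\scc_i\ \ (1\le i\le M),\qquad\sq_1,\dots,\sq_n .$$
We set $\sa_0=\spp_n$, $\sbb_0=\so$ and $\sq_0=\sbb_M$. The oriented edges and their conductivities are:
$$\begin{array}{lll}
\text{input filter, }1\le i\le n: & \spp_{i-1}\spp_i & \iota\\
 & \spp_i\so & \iota s_1\\[2pt]
\text{generator, }1\le i\le M: & \sa_{i-1}\scc_i,\ \ \scc_i\sbb_{i-1} & \iota^{2i}\kappa_i\\
 & \sa_{i-1}\sa_i,\ \ \sbb_{i-1}\sbb_i & \iota^{2i+1}\\
 & \scc_i\sa_i,\ \ \scc_i\sbb_i & \iota^{2i+1}s_2\\[2pt]
\text{output filter, }1\le i\le n: & \sq_{i-1}\sq_i & \iota^{2M+2}s_2\\
 & \sq_i\so & \iota^{2M+2}.
\end{array}$$
Here $\iota^{2i}\kappa_i$ is the conductivity of the laminate $p(1-\delta\sin py_2)$ with $p=\iota^{-2i}$, so that $|\kappa_i-1|\le\delta^2$. We fix $\nu\le\iota^{2M}\nu(\La)$ so small that $|\kappa_i(z)-\kappa_\infty|\le\iota$ for $|z|\ge1$, where $\kappa_\infty=(1-\delta^2)^{-1/2}$. By Lemma \ref{lam} and the scaling rules, every entry in the table is the conductivity of a laminate.

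The graph is planar. Draw $\so$ as a long horizontal bar. Above it draw the row $\spp$, continued by the row $\sa$. Between the bar and the row $\sa$ draw the row $\sbb$, continued by the row $\sq$. Put $\scc_i$ inside the square $\sa_{i-1}\sa_i\sbb_i\sbb_{i-1}$. Then $\spp_0$ and $\so$ reach the left end of the picture, and $\sq_n$ and $\so$ reach the right end.

We place this picture in the meridian section of the shell $\{2R/\la<|x|<R\}$ and rotate it about the axis.
\begin{itemize}
\item The edges become disjoint vertical translates of the ring $D=\{1<r<2,\ 0<x_3<1\}$. The radius $R=R(M)$ is so large that they fit in $B_{R/2}$.
\item The vertices become connected solids of revolution with disjoint closures. Each edge touches its first vertex along its lower face, its second vertex along its upper face, and no vertex elsewhere.
\item The vertices $\spp_0$ and $\so$ meet the outer sphere along the zones $\{\frac13<x_3/|x|<\frac23\}$ and $\{\frac13<-x_3/|x|<\frac23\}$ respectively. The vertices $\sq_n$ and $\so$ meet the inner sphere along the same two zones.
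\end{itemize}
We repeat this in all shells obtained by the dilations $\la^{-k}$, $k\in\Z$, and call the $k$-th copy \emph{stage} $k$. Consecutive stages are separated by the \emph{collars} $\la^{-k}\{R<|x|<2R\}$. We arrange that the vertices, and the union of all edges, vertices and collars, have Lipschitz boundary away from the origin. A fundamental domain for the dilations is
$$\Omega=\{3R/(2\la)<|x|<3R/2\}.$$

We now assign a laminate $\varrho^{\rm lam}(x,y_2)$ to each $x\in\Omega$. On an edge it is the laminate given by the table. It is the constant $1$ on the collars, a small constant $\gamma$ on the vertices, and $1/\gamma$ elsewhere. Finally we mollify $\varrho^{\rm lam}-1$ in $x$ at a small scale $\gamma'$.

Lemma \ref{lam} gives a matrix $K(x,z)$, in which we use the second eigenvalue for both horizontal directions. It is smooth in $x$ and elliptic, uniformly in $\re z>0$. We extend it to $\R^3$ by $K(\la^{-k}x,\La^kz)=K(x,z)$.

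For $J\in L^2(\R^3)$, let $P\in\dot H^1(\R^3)$ solve $\dive(K\na P)=\dive J$. The response of stage $k$, and the energy in a set $O$, are
$$G_k(z)J=-\na\bigl(P(\la^{-k}\cdot)\bigr)\big|_\Omega,\qquad\mathcal E(O)=\re\int_OK\na P\cdot\overline{\na P}\,dx .$$
The \emph{active} edges are the rings $D_i$ corresponding to $\scc_i\sbb_{i-1}$. Fix a smaller ring $D'\Subset D$, with translates $D_i'\subset D_i$, and let $\mathcal A=\bigcup_iD_i'$. For symmetric $J$ on $\mathcal A$, extended by zero, we put
$$\tilde G_kJ=G_k\Bigl(\sum_i\iota^{2i}1_{D_i}J\Bigr)\Big|_{\mathcal A},\qquad\bar J_i=\frac1{|D_i|}\int_{D_i}J\cdot\e\,dx .$$

\begin{lem}\label{net}
For large $\La$ one can choose $\gamma$ and $\gamma'$ so that the following holds for $\re z>0$. If $P\in H^1(B_{2R})$ and $\dive(K\na P)=0$ in $B_{2R}$, then
\begin{equation}\label{decay}
\mathcal E(B_{2R/\la})\lesssim\la^{-n}\mathcal E(B_{2R}).
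\end{equation}
If $\|J\|_{H^1(\mathcal A)}\le1$, then
\begin{align}
&\|\tilde G_0J\|_{L^2(D_i')}\le C^\circ\|J\|_{H^1(D_i')}+O(\iota),\label{G0}\\
&\Bigl\|\tilde G_1J+H(z)\sum_{i=1}^M\bar J_i\,\e\Bigr\|_{L^2(\mathcal A)}\lesssim\iota,\label{G1}\\
&\|\tilde G_{-1}J\|_{L^2(\mathcal A)}\le\la^{-\frac14},\qquad\|\tilde G_{-1}J\|_{L^2(\mathcal A)}\le\la^{-2}\ \text{ if }|z|\ge\la .\label{Gm}
\end{align}
Here $H$ is holomorphic, real on the real axis, $|H|\le C^\circ$, and $H(\La)\ge1/C^\circ$.
\end{lem}
\begin{proof}
{\bf Step 1. The ideal medium.} First let $\gamma=\gamma'=0$. This means that $P$ has finite energy on the edges and collars, is constant on each vertex, and satisfies the weak equation against all such functions. We denote the potential of a vertex by its name, and normalize $\so=0$ in the stage considered.

Test with functions which are affine in $x_3$ on the edges. We obtain Kirchhoff's laws with the conductivities of the table, up to the common factor $|D|$. The active edge $D_i$ carries the additional current $\iota^{2i}\bar J_i$.

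We use three elementary facts.

(a) A source-free part of the medium, seen from two terminals, has an admittance in the quadrant of $z$. Indeed the admittance is $\int K\na P\cdot\overline{\na P}$ for unit voltage. The admittance $Y$ of $B_{2R/\la}$ is $O(\la^{-1})$. For a test function supported in its outermost collar gives $|Y|\lesssim(\re Y)^{1/2}\la^{-1/2}$.

(b) A filter section multiplies the voltage by $Y'/(Y'+Y'')$. Here $Y'$ is its series admittance, and $Y''$ is its shunt admittance plus that of everything behind it. By (a), the modulus of this factor is at most $1$, and at most $|Y'|$ divided by the modulus of the shunt admittance.

(c) No net current crosses a collar. So the input voltage of a stage equals $\mathsf h$ times the output voltage of the preceding one, up to $O(\text{input current})$. The number $\mathsf h$ is an absolute constant. It is positive, by oddness in $x_3$, the maximum principle and Hopf's lemma in the upper half of the collar.

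Let $\mathsf v$ be the largest of the numbers $|\sa_i|,|\sbb_i|,|\scc_i|,|\bar J_i|$. Put $\mathsf t=s_2/(1+s_2)$, so that $|\mathsf t|\le1$ and $|1-\mathsf t|\le1$. Sum Kirchhoff's law over $\sa_i,\sbb_i$ and all later vertices other than $\so$. By (a) and (b), the total current through $\scc_i\sa_i$ and $\scc_i\sbb_i$ is $O(\iota^{2i+1}\mathsf v)$. Likewise, the output filter draws a current $O(\iota^{2M+2}\mathsf v)$. So the laws at $\scc_i,\sa_i,\sbb_i$ give, up to $O(\iota\mathsf v)$,
$$\scc_i=\tfrac12\bigl(\sa_{i-1}+\sbb_{i-1}-\bar J_i/\kappa_i\bigr),\qquad\sa_i=(1-\mathsf t)\sa_{i-1}+\mathsf t\scc_i,\qquad\sbb_i=(1-\mathsf t)\sbb_{i-1}+\mathsf t\scc_i .$$
We solve for $\sa_i\pm\sbb_i$. This gives $\mathsf v\lesssim|\spp_n|+\max|\bar J_i|$ and, up to $O(\iota\mathsf v)$,
\begin{equation}\label{marx}
\begin{split}
\scc_i-\sbb_{i-1}&=\tfrac12\bigl((1-\mathsf t)^{i-1}\spp_n-\bar J_i/\kappa_i\bigr),\\
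\sbb_M&=\tfrac12\Bigl(\bigl(1-(1-\mathsf t)^M\bigr)\spp_n-\mathsf t\sum_i\bar J_i/\kappa_i\Bigr).
\end{split}
\end{equation}

Suppose there is no source. By \eqref{switch} and (b), the input filter attenuates by $O(\la^{-n/2})$ if $|z|\ge\la$, and the output filter does so if $|z|\le\la$. Hence $|\sq_n|\lesssim\la^{-n/2}|\spp_0|$ for all $z$. The trace inequality on the collar gives $|\spp_0|^2\lesssim\mathcal E(B_{2R})$. Together with (a), this proves \eqref{decay}.

Now let $J$ be a source in stage $0$. The generator exchanges a current $O(\iota^2\mathsf v)$ with $\spp_n$. The energy of the input filter and of everything outside it is therefore $O(\iota^2\mathsf v|\spp_n|)$. This energy is also at least $c\iota|\spp_n|^2$. So $\spp_n=O(\iota)$.

On $D_i$, the function $P$ is the sum of an affine function and the solution with source $J$ which vanishes on the two faces. Thus \eqref{marx} gives \eqref{G0}.

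Traversing the input filter backwards, we get $|\spp_0|\le|\spp_1|\lesssim1$, and $|\spp_1|\lesssim\la^{-(n-1)/2}$ if $|z|\ge\la$. The energy outside $B_R$ is $O(|\spp_1|^2)$. After rescaling, $\|\tilde G_{-1}J\|_{L^2}\lesssim\iota^{-M}\la^{-1/2}|\spp_1|$. This gives \eqref{Gm} with room to spare.

Let $H_1,H_2$ be the voltage ratios of the two unloaded filters. By (b) and \eqref{switch}, they are bounded by $1$, and $H_1(1)$, $H_2(\La)$ and $\mathsf t(\La)$ tend to $1$. The loads change the ratios by $O(\iota)$. Stage $1$ has no source and works at the frequency $z/\La$. By (c) and \eqref{marx}, the field on its $i$-th active edge is
$$\tfrac12\bigl(1-\mathsf t(z/\La)\bigr)^{i-1}H_1(z/\La)\,\mathsf h\,H_2(z)\,\sbb_M\,\e+O(\iota).$$
At each frequency either $H_1$ or $\mathsf t$ is $O(\la^{-1/2})$, so the power of $1-\mathsf t$ may be dropped. Also $\mathsf t/\kappa_i=\mathsf t/\kappa_\infty+O(\iota)$. This gives \eqref{G1} with
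$$H(z)=\frac{\mathsf h}{4\kappa_\infty}H_1(z/\La)H_2(z)\mathsf t(z).$$

\smallskip\noindent{\bf Step 2. The actual medium.} Fix $\La$ and $\nu$, keep $\gamma'=0$, and let $\gamma\to0$. If one of the estimates failed with doubled constants, we would have sequences $z_j$, $J_j$ and $P_j$ of bounded energy violating it. For \eqref{decay} we normalize $\mathcal E(B_{2R})=1$. We may assume that $z_j$ converges in the compactified half-plane and that $J_j$ converges in $L^2$. After subtracting constants, we may also assume that $P_j$ converges weakly in $H^1$ on each edge, vertex and collar. The limit $P$ is constant on vertices.

Take an ideal test function which is constant near $0$ and near infinity, and extend it to the insulator as an $H^1$ function. The insulator contributes $O(\gamma^{1/2})$ to the weak equation. Such test functions are dense, as one sees by cutting off in a collar and using Poincar\'e's inequality. So $P$ is an ideal solution.

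If there is a source, testing with $\bar P_j$ shows that the total energies converge. In the case of \eqref{decay}, test with $\chi\bar P_j$, where $\chi=1$ on $B_R$ and $\na\chi$ is supported in the collar. Rellich's theorem shows that the energies weighted by $\chi$ converge. By lower semicontinuity, no energy is lost in any part of the medium. So the quantities in \eqref{decay}--\eqref{Gm} converge to their ideal values, which is a contradiction.

Finally fix $\gamma$ and let $\gamma'\to0$. The coefficients are now uniformly elliptic and converge almost everywhere, and the same argument applies.
\end{proof}

Iterate \eqref{decay}, and use the symmetry of the matrix $K$ when $k<0$. This gives, in operator norm on $L^2$,
\begin{equation}\label{far}
\|\tilde G_k(z)\|\le\la^{-n|k|/5}=\La^{-2N|k|}\qquad(|k|\ge2).
\end{equation}
For arbitrary sources in a fixed shell, $G_k$ obeys the same bound for all $k$, with a constant depending on the medium.

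\subsection{The cascade}
For a velocity $v$ on $\R^-\times\R^3$ we write
$$v_k(t,x)=\la^{-k}v(\La^{-k}t,\la^{-k}x)$$
for its expression in the variables of stage $k$. The fields $E$ and $S$ below scale as velocities. For densities the prefactor is $1$, and for forces it is $\la^{-3k}$. A field is \emph{self-similar} if these expressions do not depend on $k$.

We solve the homogenized problem with a small additional force $\pa_tS$. This force will later absorb errors. Let $\|S\|_*=\sup_k\|S_k\|_{\cS(H^{m+3}(\Omega))}$, where $S$ is understood to be locally $H^{m+3}$ in $\R^3\setminus\{0\}$.

\begin{prop}\label{P4}
One can fix $M$, $\La$, $\nu$, the medium, and $\eta_0>0$ so that the following holds. For each symmetric $S$ with $\|S\|_*\le\eta_0$ there are a symmetric field $E$ and densities $\vin_k(x,y)$, axisymmetric in $x\in\Omega$, with these properties.
\begin{itemize}
\item[(1)] $E=S-\na P$ for some $P$. The $E_k$ are bounded in $\cS(H^m(\Omega))$, and $|E_k|\ge1$ on $[-1,0]\times O$ for a fixed open set $O\subset\Omega$.
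\item[(2)] The $\vin_k$ are bounded below, and bounded in $C^m(\Omega;H^s(\mathbb T))$ for every $s$. They equal $\varrho^{\rm lam}$ outside $\mathcal A$.
\item[(3)] The cell problems with data $\vin_k(x,\cdot)$ and forcing $E_k(\cdot,x)$ have regular solutions. The field whose expression in stage $k$ is their mean velocity is solenoidal.
\end{itemize}
All bounds are uniform in $k$ and $S$. If $S$ is self-similar, so is the solution. The solution depends sequentially continuously on $S$ for the weak topologies.
\end{prop}
\begin{proof}
We replace $E,S$ by $AE,AS$. Fix a nonzero axisymmetric $\chi_0\in C_c^\infty(D';[0,1])$, and repeat it on each $D'_i$. Let $\mathcal J$ be the space of symmetric $j\in C^{m,1/2}(\mathcal A;\cS)$ which vanish outside the support of $\chi_0$. Define
$$j^*=\chi_0^2\,e^t\mathbf n,\qquad\Phi[j]=-c\,H(\La\pa_t)\sum_{i=1}^M\bar j_i .$$
We choose $c$ so that $\Phi[j^*]=e^t$. Since $\mathbf n_1<0$ and $H(\La)\ge1/C^\circ$, we have $0<c\le C^\circ/M$. Hence $\|\Phi\|_{\mathcal J\to\cS}\le C^\circ$.

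Let $(j_k)$ be a bounded sequence in $\mathcal J$. Put the source $\iota^{2i}cj_k(\La t,x)$ on $D_i$ in stage $k$. Let $E=S-\na P$ be the field for which $K(\pa_t)E$ plus these sources is solenoidal, obtained by summing the responses. The part of $E_k$ due to the $j$'s is, on $\mathcal A$,
\begin{equation}\label{sum}
c\sum_{l\in\Z}\bigl[\tilde G_l(\La\pa_t)j_{k-l}\bigr](\La^{1-l}t).
\end{equation}
By \eqref{far}, Lemma \ref{signal} and interior elliptic estimates, the corresponding series on $\Omega$ converges in $\cS(H^m)$. The part due to $S$ is bounded in $\cS(H^{m+3})$ by $C'\|S\|_*$, where $C'$ depends on the medium. We claim that, near the support of $\chi_0$,
\begin{equation}\label{input}
E_k=\Phi[j_{k-1}]\e+b_k,\qquad\|b_k\|_{C^{m,1/2}(\mathcal B)}\le\Bigl(\frac{C^\circ}M+o(1)\Bigr)\sup_l\|j_l\|_{\mathcal J}+C'\|S\|_* .
\end{equation}

We check this term by term in \eqref{sum}. On an active edge without source, $P$ solves an equation with constant coefficients. There $L^2$ bounds give interior bounds in $H^{m+3}$, and $\cS(H^{m+3})\subset C^{m,1/2}(\cS)$.

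For $l=1$, \eqref{G1} gives the main term. The error has norm $O(\ell\iota)=o(1)$ in $\mathcal B$. The terms with $|l|\ge2$ sum to $o(1)$, by \eqref{far} and Lemma \ref{signal}(3).

The term $l=-1$ is $b''(\La t)$, with $b''=c\,\tilde G_{-1}(\pa_t)[j_{k+1}(\La\,\cdot)]$. Extend $j_{k+1}$ evenly to $t>0$. Then \eqref{Gm} gives, for $j_{k+1}$ of norm one,
$$\|\dot b''\|_{L^2(\R^-)}\lesssim\la^{\frac34}\|j_{k+1}(\La\,\cdot)\|_{L^2}+\la^{-2}\|\pa_t[j_{k+1}(\La\,\cdot)]\|_{L^2}\lesssim\la^{-\frac14}.$$
For $t\le-1$, causality gives $\|\dot b''\|_{L^2(-\infty,t)}\lesssim\la\psi(\La t)=o(1)\psi(t)$. So $\|b''\|_\cS=o(1)$.

The term $l=0$ is also a function of $\La t$. By \eqref{G0}, the interaction between different active edges is $O(\iota)$. The action of $D_i$ on itself is
$$-\na\bigl(\Delta+(\kappa_i-1)\pa_3^2\bigr)^{-1}\dive\quad\text{on }\R^3,$$
plus a smoothing operator of norm at most $C^\circ$. Expand in powers of $\kappa_i(\La\pa_t)-1$, which has norm at most $\delta^2$ on $\cS$. The coefficients are Calder\'on-Zygmund operators whose kernel bounds grow polynomially with the order. The classical H\"older estimate for such operators holds for compactly supported functions with values in any Banach space. So this term is at most $C^\circ c\|j_k\|_{\mathcal J}$, and \eqref{input} is proved.

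Choose $\eta_1>0$, independent of $M$, with $\|\Phi\|\eta_1\le\eta$. Consider the complete metric space of sequences $(j_k,\alpha_k)$ such that
$$\|j_k-j^*\|_{\mathcal J}\le\eta_1,\qquad\Phi[j_k](0)=1,\qquad|\alpha_k-1|\le\tfrac12 .$$
Then $f_k=(\Phi[j_{k-1}]-e^t)\e$ lies in the ball of radius $\eta$ of $\cS_0$. Set
$$\tilde j_k=\chi_0^2\,\cN\bigl(f_k,b_k,\sqrt{c\alpha_k}\,\chi_0\bigr),\qquad\alpha_k'=1/\Phi[\tilde j_k](0),\qquad j_k'=\alpha_k'\tilde j_k .$$
By Proposition \ref{P3} and \eqref{input}, both $\tilde j_k-j^*$ and its Lipschitz constant with respect to $(j,\alpha)$ are at most $C^\circ M^{-1/2}+o(1)+C^\circ C'\|S\|_*$. Choose $M$ large, then $\La$ large, then $\nu$ and the medium, and then $\eta_0$ small. The map $(j,\alpha)\mapsto(j',\alpha')$ is now a contraction of our space.

At its fixed point, we give each $x\in D_i'$ the density of Proposition \ref{P3} with parameters $(f_k,b_k(x),\sqrt{c\alpha_k}\chi_0(x))$, rescaled as in \eqref{cellscal} with $p=\iota^{-2i}$. Where $\chi_0=0$ this is the laminate. By \eqref{flux}, the nonlinear part of the mean velocity is $A\iota^{2i}cj_k(\La t,x)$. This is exactly the source we put there, so (3) holds. Properties (1) and (2) follow from the construction; for the lower bound we use that $\eta$ is small and $A$ is large.

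Finally, suppose that a sequence of forces $S$ converges weakly. Along a subsequence, the $j_k$ and $E_k$ converge uniformly, and their time derivatives converge weakly. The systems \eqref{cell} and \eqref{ode} are linear in $\dot E$. So the corrugations and the cell solutions converge to those of the limit. The limit is thus a fixed point, and uniqueness identifies it. Uniqueness also gives the statement on self-similarity.
\end{proof}

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{S5}

All parameters except $\ep$ are now fixed, and constants may depend on them. All fields are symmetric. Let $I=[-1,-\La^{-1}]$. For forces $F$ and velocities $w$ we define
\begin{align*}
\|F\|_{\cZ^s}&=\sup_{k}\sup_{t\le0}\ (1-t)^{N}\|F_k\|_{L^2(-\infty,t;H^s(\Omega))},\qquad\|F\|_\cY=\sup_k\|F_k\|_{L^2(I\times\R^3)},\\
\|w\|_\cX&=\|\pa_tw\|_\cY+\ep^2\|\na^2w\|_\cY+\ep\sup_{t<0}|t|^{\frac14}\|\na w(t)\|_{L^2(\R^3)} .
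\end{align*}
Elements of $\cX$ are solenoidal and take values in $\dot H^1\subset L^6$. We write $\tilde\cZ^s$ for the norm with $N-3$ in place of $N$. Note that $\|S\|_*\approx\|\pa_tS\|_{\cZ^{60}}$.

Agmon's inequality gives
\begin{equation}\label{agmon}
\sup_k\|w_k\|_{L^2(I;L^\infty)}\lesssim\ep^{-\frac32}\|w\|_\cX,\qquad\|\ep w\cdot\na w'\|_\cY\lesssim\ep^{-\frac32}\|w\|_\cX\|w'\|_\cX .
\end{equation}
For $t'<t$ we have $\|w(t)-w(t')\|_{L^2}\lesssim|t'|^{1/4}\|w\|_\cX$. To estimate the dyadic block of $w(t)$ at frequency $2^j$, use this with $|t'|=\max(|t|,2^{-2j})$, together with the bound for $\na w(t')$. We get
\begin{equation}\label{besov}
\sup_{t<0}\|w(t)\|_{\dot B^{1/2}_{2,\infty}}\lesssim\ep^{-1}\|w\|_\cX .
\end{equation}

We separate the remote past of each stage from the rest. Put $T=\ep^{-1/400}$. Let $\zeta$ be a fixed smooth function of $t/(T|x|^2)$ such that, for $x\in\Omega$, $\zeta=0$ if $t\le-T$ and $\zeta=1$ if $t\ge-cT$. Since
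\begin{equation}\label{unfold}
\|F\|_{L^2(I\times\R^3)}^2=\sum_k\la^k\|F_k\|^2_{L^2(\La^kI\times\Omega)},
\end{equation}
we have
\begin{equation}\label{split}
\|\zeta F\|_{\cZ^s}\lesssim T^3\|F\|_{\tilde\cZ^s},\qquad\|(1-\zeta)F\|_\cY\lesssim T^{4-N}\|F\|_{\tilde\cZ^0}\le\ep^{12}\|F\|_{\tilde\cZ^0}.
\end{equation}

\begin{prop}\label{P5}
For $\|S\|_*\le\eta_0$ and small $\ep$, there are $(\bar\rho,\bar v,\bar p)$ with $\dive\bar v=0$ such that, with $\bar a=\pa_t\bar v+\ep\bar v\cdot\na\bar v$,
\begin{equation}\label{app}
\pa_t\bar\rho+\ep\bar v\cdot\na\bar\rho=\ep^2\mathsf r,\qquad\bar\rho\,\bar a-\nu\ep^2\Delta\bar v+\na\bar p=\pa_tS+\ep f+\ep^2\mathsf R .
\end{equation}
One has $\|\bar v\|_\cX+\|f\|_{\tilde\cZ^{54}}+\|\mathsf R\|_{\tilde\cZ^0}\lesssim1$. In the variables of each stage, on $\Omega$,
$$\bar\rho\approx1,\qquad|\ep\na\bar\rho|\lesssim1,\qquad|\bar v|+|\ep\na\bar v|\lesssim(1-t)^{2-N},\qquad\|\mathsf r\|_{L^1(L^2)}\lesssim1,$$
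and $\bar a$ decays at rate $N-3$ in $L^\infty$. Moreover $\bar\rho=1$ on $\{1.1R\le|x|\le1.9R\}$, and $\|\bar v(t)\|_{L^2(\Omega)}\gtrsim1$ for $t\in I$.
\end{prop}
\begin{proof}
Work in one stage, and let $(\varrho,V,Q)(t,x,y)$ be the cell solutions of Proposition \ref{P4}. Their derivatives in $x$ solve \eqref{lincell}, with sources made of derivatives of $\dot E$ and products of lower derivatives. By Lemma \ref{lin} and Sobolev's embedding, those of order at most $m-2$ satisfy the bounds of that lemma, uniformly in $x$.

Write $V-\langle V\rangle=(\pa_2\Psi_0,-\pa_1\Psi_0)$ with $\langle\Psi_0\rangle=0$. With $y=(x_3,r)/\ep$, we set
\begin{gather*}
\bar\rho=\varrho+\ep\sigma,\qquad\bar p=\pa_tP+\ep Q+\ep^2q,\\
\bar v=\langle V\rangle+\curl\bigl((\ep\Psi_0+\ep^2\Psi_1)\,e_3\times e_r\bigr).
\end{gather*}
The field $\bar v$ is solenoidal by Proposition \ref{P4}(3). Insert this in \eqref{INSe}. By \eqref{cell}, the terms of order zero reduce to $\pa_tS$. The terms of order $\ep$ are the left sides of \eqref{lincell} for $\sigma$, $q$ and $U=(\pa_2\Psi_1,-\pa_1\Psi_1)$, plus known terms with at most one derivative in $x$. We apply the second part of Lemma \ref{lin}. What remains at this order is $\ep f(t,x)$, which is independent of $y$ and has $m-3=54$ derivatives.

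The remaining terms carry a factor $\ep^2$. They involve at most four derivatives in $x$ of the cell solutions and at most one time derivative. They obey the stated bounds, since passing from $\pa_tV$ to $V$ costs only one in the rate of decay. Near the axis and inside the collars nothing depends on $y$. So the fields are regular there, and the stages fit together. The bound in $\cX$ follows by summing over the stages as in \eqref{unfold}. The lower bound follows from $\langle\varrho V\rangle=E$ and Proposition \ref{P4}(1).
\end{proof}

We now define a map whose fixed points are exact solutions. Its domain $\mathcal K$ is the set of $(S,F,F^c,w)$ such that $F$ is supported in the support of $\zeta$ and
$$\|S\|_*\le\eta_0,\qquad\|F\|_{\cZ^0}\le\ep^{\frac74},\qquad\|F^c\|_\cY\le\ep^{10},\qquad\|w\|_\cX\le\ep^{\frac53}.$$
The three forces have different roles. Errors which are smooth in $x$ are absorbed by $S$, and so by the homogenized problem. The other errors of each stage are absorbed by $F$, through a Cauchy problem for that stage alone. Errors in the remote past of a stage are very small and are absorbed by $F^c$.

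\medskip\noindent{\bf The density.} Let $v=\bar v+w$. By \eqref{agmon} and Proposition \ref{P5},
\begin{equation}\label{disp}
\int_t^0\|\ep v\|_{L^\infty(\R^3)}\lesssim\ep|t|^{\frac12}.
\end{equation}
In the variables of stage $k$, let $\rho^{[k]}$ be the function transported by $\ep v$, forwards and backwards in time, which equals $1_\Omega(\bar\rho-1)$ at $t=-T$. It is well defined by the theory of DiPerna and Lions \cite{DL}. By \eqref{disp}, its support moves by at most $C\ep T^{1/2}$ after the time $-T$.

So any two of these functions have disjoint supports at late times. Their product is also transported, and hence vanishes at all times. Therefore
$$\rho=1+\sum_k\rho^{[k]}$$
satisfies $\pa_t\rho+\ep v\cdot\na\rho=0$ and $\rho\approx1$. By \eqref{disp} again, in the variables of stage $k$,
\begin{equation}\label{local}
\rho=1+\rho^{[k]}\quad\text{on }[-T,0)\times\Omega^+,\qquad\Omega^+=\{1.4R/\la<|x|<1.6R\}.
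\end{equation}

\begin{lem}\label{core}
There is a unique $w^c\in\cX$ with $\rho\pa_tw^c-\nu\ep^2\Delta w^c+\na q^c=F^c$. It satisfies $\|w^c\|_\cX\lesssim\|F^c\|_\cY\le\ep^{10}$.
\end{lem}
\begin{proof}
For any measurable $\rho\approx1$, testing with $\pa_tw^c$ gives
$$\nu\ep^2\frac d{dt}\|\na w^c\|_{L^2}^2+\|\sqrt\rho\,\pa_tw^c\|_{L^2}^2\le\|F^c/\sqrt\rho\|_{L^2}^2 .$$
The Stokes estimate then controls $\ep^2\na^2w^c$ and $\na q^c$. By the method of continuity, the Cauchy problem is uniquely solvable in $\dot H^1$. The numbers $\mathsf x_k=\ep\|\na w^c_k(-1)\|_{L^2}$ satisfy $\mathsf x_{k+1}\le\la^{-1/2}(\mathsf x_k+C\|F^c\|_\cY)$. Starting from zero at a time which tends to $-\infty$, we obtain existence and the bound. The same recursion gives uniqueness.
\end{proof}

\noindent{\bf The local problems.} In the variables of stage $k$, solve on $[-T,0)\times\R^3$, with zero data and $\dive w^\flat=0$, the linear system
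\begin{equation}\label{loc}
\begin{cases}
(1+\rho^{[k]})\bigl(\pa_tw^\flat+\ep1_{\Omega^+}(\bar v\cdot\na w^\flat+w^\flat\cdot\na\bar v)\bigr)+\zeta\sigma\bar a-\nu\ep^2\Delta w^\flat+\na q=1_\Omega F,\\
\pa_t\sigma+\ep v\cdot\na\sigma=-1_\Omega\bigl(\ep(w^\flat+w^c)\cdot\na\bar\rho+\ep^2\mathsf r\bigr).
\end{cases}
\end{equation}
By \eqref{disp}, $\sigma$ is supported in $\Omega$. Take a radial $\chi\in C_c^\infty(\Omega^+)$ equal to $1$ on $\Omega$, and put $\mathbf A=\curl(-\Delta)^{-1}w^\flat$. Let $w^\sharp$ be the sum over all stages of the fields
$$\curl(\chi\mathbf A)=\chi w^\flat+\na\chi\times\mathbf A,$$
extended by zero to $t<-T$ and returned to the original variables. We sum $\sigma$ and $q^\sharp=\chi q$ in the same way.

\begin{lem}\label{locl}
One has
\begin{equation}\label{sharp}
\rho\bigl(\pa_tw^\sharp+\ep\bar v\cdot\na w^\sharp+\ep w^\sharp\cdot\na\bar v\bigr)+\zeta\sigma\bar a-\nu\ep^2\Delta w^\sharp+\na q^\sharp=F+F'+F'',
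\end{equation}
where
$$\|w^\sharp\|_\cX+\|F'\|_{\tilde\cZ^1}\lesssim\ep^{\frac74},\qquad\|F''\|_{\tilde\cZ^0}+\|\ep w^\sharp\cdot\na w^\sharp\|_{\tilde\cZ^0}\lesssim\ep^2 .$$
\end{lem}
\begin{proof}
Test the first equation of \eqref{loc} with $\pa_tw^\flat$, and use the Stokes estimate and the $L^2$ transport estimate. This gives the hypotheses of Lemma \ref{gron} with $t_*=-T$, $N_1=N$, $N_2=N-3$, and
\begin{gather*}
\mathsf e(t)^2=\int_{-T}^t\|(\pa_tw^\flat,\ep^2\na^2w^\flat,\na q)\|_{L^2}^2+\ep^2\sup_{[-T,t]}\|\na w^\flat\|_{L^2}^2,\\
\mathsf g=\|(\bar v,\ep\na\bar v,\bar a)\|_{L^\infty(\Omega^+)},\qquad F_0=\ep^{\frac74}.
\end{gather*}
Lemma \ref{core} gives
\begin{equation}\label{wc}
\|w_k^c(t)\|_{H^1(\Omega)}\lesssim\ep^9|t|^{-\frac14},
\end{equation}
so we may take $\sigma_0\lesssim\ep^9T+\ep^2$. Hence $\mathsf e(t)\lesssim\ep^{7/4}(1-t)^{-N}$, and $\|w^\flat(t)\|_{L^2}\lesssim\ep^{7/4}(1-t)^{1/2-N}$. These estimates also give existence and uniqueness for \eqref{loc}.

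Multiply the first equation by $\chi$. Use \eqref{local} and the fact that $\rho=1$ on the support of $\na\chi$. We obtain \eqref{sharp}, where $F'$ is the sum over the stages of
$$q\na\chi+\na\chi\times\pa_t\mathbf A .$$
This term gains one derivative: its $H^1$ norm is at most $C\|(\na q,\pa_tw^\flat)\|_{L^2}$. The other commutators form $F''$. They come from the transport and viscous terms, and their $L^2$ norm is at most $C\ep(\|w^\flat\|_{L^2}+\ep\|\na w^\flat\|_{L^2})$. The bound in $\cX$ follows by summing over the stages. Agmon's inequality bounds the quadratic term by $C\ep^{-3/2}\ep^{7/2}$, as at most two stages overlap at any point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal M$ be a smoothing operator in $x$ which commutes with the scaling and the symmetries. To define it, use a radial partition of unity invariant under dilation by $\la$. Convolve each piece, in the variables of its stage, with a radial kernel of width $\ep^{1/60}$ and mass one whose moments of orders $1$ to $60$ vanish. Put
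\begin{align*}
\mathcal R_1&=\mathcal M(\ep f+F'),\\
\mathcal R_2&=(1-\mathcal M)(\ep f+F')+\ep^2\mathsf R+F''+\ep\rho\bigl(\bar v\cdot\na w^c+w^c\cdot\na\bar v+w^\sharp\cdot\na w^\sharp\bigr),\\
\mathcal R_3&=(1-\zeta)(\rho-\bar\rho)\bar a+\ep\rho\bigl(w^\sharp\cdot\na w^c+w^c\cdot\na w^\sharp+w^c\cdot\na w^c\bigr).
\end{align*}
By Proposition \ref{P5}, Lemmas \ref{core} and \ref{locl}, and \eqref{agmon}, \eqref{split}, \eqref{wc},
\begin{align*}
\|\mathcal R_1\|_{\tilde\cZ^{60}}&\lesssim\ep^{1-\frac6{60}}+\ep^{\frac74-\frac{59}{60}}\lesssim\ep^{\frac34},\\
\|\mathcal R_2\|_{\tilde\cZ^0}&\lesssim\ep^{1+\frac{54}{60}}+\ep^{\frac74+\frac1{60}}+\ep^2\lesssim\ep^{\frac74+\frac1{60}},\\
\|\mathcal R_3\|_\cY&\lesssim\ep^{12}+\ep^{-\frac32+\frac74+10}\lesssim\ep^{10+\frac14}.
\end{align*}
We define the image $(\hat S,\hat F,\hat F^c,\hat w)$ of $(S,F,F^c,w)$ by $\hat S(-\infty)=0$ and
$$\pa_t\hat S=-\zeta\mathcal R_1,\qquad\hat F=-\zeta\mathcal R_2,\qquad\hat F^c=-(1-\zeta)(\mathcal R_1+\mathcal R_2)-\mathcal R_3,\qquad\hat w=w^\sharp+w^c .$$
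Since $T^3\ep^{1/60}\to0$, the estimates \eqref{split} show that $\mathcal K$ is mapped into itself for small $\ep$. Fix such an $\ep$.

The set $\mathcal K$ is convex. It is compact and metrizable for the weak topology of $L^2_{\rm loc}(\R^-\times(\R^3\setminus\{0\}))$. We check that the map is continuous, by taking a convergent sequence in $\mathcal K$.
\begin{itemize}
\item By Proposition \ref{P4}, and the bounds and uniqueness in Lemma \ref{lin}, $\bar\rho$, $\bar v$ and their gradients converge locally uniformly. The fields $\bar a,f,\mathsf r,\mathsf R$ converge weakly.
\item By the Aubin-Lions lemma, $w$ converges strongly in $L^2_{\rm loc}$. The stability theorem of \cite{DL} then gives strong local convergence of $\rho$.
\item Along a subsequence, $w^c$ and $w^\flat$ converge strongly in $L^2_{\rm loc}$, and $\sigma$ converges in $C_t(L^2_{\rm weak})$. As $\bar a$ is locally bounded in $L^2_t(C^1)$, the product $\sigma\bar a$ converges in distributions.
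\end{itemize}
So the limits solve the limiting linear problems, and uniqueness identifies them. In every other product at most one factor converges only weakly. The map is thus continuous.

The map also preserves the closed convex subset of self-similar elements. The Schauder-Tychonoff theorem gives a fixed point in this subset.

At the fixed point $w=w^\sharp+w^c$. In each stage, on the support of $1_\Omega\na\bar\rho$, this equals $w^\flat+w^c$. So $1_\Omega(\rho-\bar\rho)$ solves the second equation of \eqref{loc} with zero data. Hence $\zeta\sigma=\zeta(\rho-\bar\rho)$. Add \eqref{app}, \eqref{sharp} and the equation for $w^c$. With $p=\bar p+q^\sharp+q^c$ we find
$$\rho(\pa_tv+\ep v\cdot\na v)-\nu\ep^2\Delta v+\na p=\pa_tS+F+F^c+\mathcal R_1+\mathcal R_2+\mathcal R_3=0$$
for $x\ne0$. Since $v\in\cX$, the terms other than $\na p$ lie in $\cY$. So the equation holds on $\R^3$, and $(\rho/(\nu\ep^2),\ep v)$ is a symmetric self-similar strong solution of \eqref{INS}.

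The upper bounds in \eqref{rate} follow from $v\in\cX$ and \eqref{besov}. For $t\in I$ and every $k$ we have $\|\bar v_k(t)\|_{L^2(\Omega)}\gtrsim1$, while $\|w_k(t)\|_{L^2(\Omega)}\lesssim\ep^{2/3}$. So $\|\na v_k(t)\|_{L^2(\R^3)}\gtrsim1$ by Sobolev's inequality. This is the lower bound, and Theorem \ref{thm1} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
None of the estimates above used self-similarity. We repeat the argument on the whole set $\mathcal K$, and remove the lowest frequencies at $t=-1$. To do so, we allow the elements of $\cX$ to jump at $t=-1$, and take $\pa_tw$ separately on each side.

Let $\mathsf P$ be the Fourier projection onto $|\xi|\le\xi_0$. The estimate \eqref{besov}, applied for $t<-1$, shows that the left limit $v(-1^-)$ of $v=\bar v+w$ satisfies
$$\|\na\mathsf Pv(-1^-)\|_{L^2}\lesssim\ep^{-1}\xi_0^{1/2},\qquad(1-\mathsf P)v(-1^-)\in H^1(\R^3).$$
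Let $w^*=0$ for $t<-1$. For $t\ge-1$, let $w^*$ solve the equation of Lemma \ref{core} with zero force and with $w^*(-1)=-\mathsf Pv(-1^-)$. Choosing $\xi_0=\ep^{20}$, we get $\|w^*\|_\cX\lesssim\ep^{10}$. So all the estimates remain valid when $w^c$ is replaced by $w^c+w^*$. The map is still continuous, and it has a fixed point.

This fixed point solves \eqref{INSe} on $(-1,0)$, with initial velocity $(1-\mathsf P)v(-1^-)\in H^1$. Since $\pa_tv$ and $\na^2v$ are in $L^2_{\rm loc}([-1,0);L^2)$, we have $v\in C([-1,0);H^1)$. The jump $w^*(-1)$ belongs to $\dot B^{1/2}_{2,\infty}\cap\dot H^1$, so \eqref{rate} follows as before. A translation in time gives Theorem \ref{thm2}.
\end{proof}

\appendix
\section{Tool box on linear instability}\label{SA}

The vorticity equation linearized at the flow $(\sin y_2,0)$ has, at frequency $\mu\neq0$ in $y_1$, the generator
$$\mathsf L=\mathsf J\mathsf H,\qquad\mathsf J=-i\mu\sin y_2,\qquad\mathsf H=1+(\pa_2^2-\mu^2)^{-1}.$$
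The instability below goes back to \cite{MS}. We include a proof of the form that we use.

\begin{lem}\label{A1}
On each $H^s(\R/2\pi\Z)$, the spectrum of $\mathsf L$ is imaginary if $|\mu|>1$. If $0<|\mu|<1$, it is imaginary except for two simple real eigenvalues $\pm\omega_0\ne0$.
\end{lem}
\begin{proof}
The operator $\mathsf L$ is a compact perturbation of $\mathsf J$. So its spectrum off the imaginary axis consists of eigenvalues with smooth generalized eigenfunctions, and we may work in $L^2$. If $|\mu|>1$, then $\mathsf H$ is positive definite and $\mathsf L$ is skew-adjoint for the product $(\mathsf H\cdot,\cdot)$.

Let $0<|\mu|<1$. The operator $\mathsf J$ exchanges the even and odd Fourier modes. The operator $\mathsf H$ preserves them, with restrictions $\mathsf H_e$ and $\mathsf H_o$. Here $\mathsf H_o>0$, while $\mathsf H_e$ has exactly one negative direction. On the even modes $\mathsf L^2=-\mathsf A\mathsf H_e$, where $\mathsf A=\mathsf J^*\mathsf H_o\mathsf J$ is nonnegative and injective.

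The nonzero spectrum of $\mathsf A\mathsf H_e$ is, with multiplicities, that of the self-adjoint operator $\mathsf A^{1/2}\mathsf H_e\mathsf A^{1/2}$. Since $\mathsf A^{1/2}$ has dense range, the negative spectrum of the latter is one simple eigenvalue $-\omega_0^2$. On the odd modes, $\mathsf L^2$ has the same nonzero spectrum as on the even ones. Finally, the shift $y_2\mapsto y_2+\pi$ conjugates $\mathsf L$ to $-\mathsf L$.
\end{proof}

\begin{lem}\label{A2}
Let $L$ be a bounded operator on a Hilbert space, and let $\omega>0$. Consider $X'=(L+B(\theta))X$ for $\theta\ge\theta_0$, where $\sup_\theta\int_\theta^{\theta+1}\|B\|$ is small enough.
\begin{itemize}
\item[(1)] If the spectrum of $L$ lies in $\re z\le\omega$, the propagator from $\theta'$ to $\theta$ is $O(e^{3\omega(\theta-\theta')/2})$.
\item[(2)] Suppose that $L$ has a simple eigenvalue $\varsigma$ with $\re\varsigma=\omega$ and eigenvector $X_*$, and that the rest of the spectrum lies in $\re z<\omega/3$. Write $X=\alpha(X_*+h)$, with $h$ in the complementary spectral subspace. If $h(\theta_0)$ is small, then $|\alpha'/\alpha-\varsigma|\lesssim\|B\|$ and
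$$\|h(\theta)\|\lesssim e^{-\omega(\theta-\theta_0)/2}\|h(\theta_0)\|+\int_{\theta_0}^\theta e^{-\omega(\theta-\theta')/2}\|B(\theta')\|\,d\theta'.$$
\item[(3)] Suppose in addition that $B(\theta)\to0$. Then $h\to0$ for every solution which is not $O(e^{\omega\theta/2})$. If the spectrum of $L$ in $\re z<0$ is $\{-\omega\}$, there is a nonzero solution which is $O(e^{-3\omega\theta/4})$.
\end{itemize}
The constants are uniform under small perturbations of $L$.
\end{lem}
\begin{proof}
Part (1) follows from Duhamel's formula and Gronwall's lemma. In (2), as long as $\|h\|\le1$, we have $\alpha'/\alpha=\varsigma+O(\|B\|)$ and $h'=(L-\varsigma)h+O(\|B\|)$. Duhamel's formula and a continuity argument give the claim.

For (3), the operators $L-\omega/2$ and $L+3\omega/4$ have exponential dichotomies. These persist under small bounded perturbations, with the same dimensions \cite[Chapter IV]{DK}. For the first, the bounded solutions form a subspace of codimension one, complemented by a solution as in (2). For the second, they form a subspace of dimension at least one.
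\end{proof}

\end{document}
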